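\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}\newcommand{\II}{\mathbb I}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}\newcommand{\cD}{\mathcal D}
\newcommand{\lc}{\lesssim}\newcommand{\by}{\mathbf y}
\newcommand{\La}{\Lambda}\newcommand{\ka}{\kappa}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Bochner--Riesz means near $L\log\log L$]{Bochner--Riesz means at the critical index:\\ convergence near $L\log\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We review the almost everywhere convergence problem for Bochner--Riesz means of critical order, and then estimate their maximal operator near $L^1$. For $d\ge7$ the estimate is optimal up to a power of the iterated logarithm. For every $d\ge2$ it gives convergence in a class in which one-dimensional Fourier series can diverge everywhere.

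\section*{Overview}

\subsubsection*{The critical index}
Let $d\ge2$. On $\mathbb R^d$ or $\mathbb T^d$ let $R_t$ have multiplier $(1-|\xi|^2/t^2)_+^{(d-1)/2}$, and put $R_*f=\sup_{t>0}|R_tf|$. The Euclidean kernel of $R_1$ is bounded and equals
\begin{equation}\label{ker}
c_d|x|^{-d}\cos(|x|-d\pi/2)+O(|x|^{-d-1}),\qquad |x|\ge1 .
\end{equation}
Stein proved that $R_tf\to f$ almost everywhere for $f\in L(\log L)^2(\mathbb T^d)$ \cite{St58}, and that this fails in $L^1$ \cite{St61}. Each single $R_t$ is nevertheless of weak type $(1,1)$, by Christ \cite{Ch}. The extrapolation method of Antonov \cite{An} and Sj\"olin and Soria \cite{SS} improves Stein's class to $L\log L\log\log\log L$, which is the best I have found in the literature. See \cite{LTW}, \cite{KS} for related results and \cite{Lu} for a survey of open problems. We ask how much integrability convergence really requires.

\subsubsection*{Comparison with one dimension}
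For $d=1$ the $R_t$ are the partial sums. Convergence in $L\log L$ was announced recently in \cite{OA}. Konyagin \cite{Ko} constructed everywhere divergent series in $L\omega(L)$ whenever $\omega(v)=o(\sqrt{\log v/\log\log v})$. We shall see that his theorem has no analogue for $d\ge 2$.

\subsubsection*{The method}
Lee, Rogers and Seeger \cite{LRS}, building on \cite{HNS}, obtain endpoint bounds for superpositions of spherical waves by a dichotomy of densities. Dense clusters are rare and are removed by counting, while in the sparse remainder different spheres hardly interact. A loosely similar dichotomy appears here for the Taylor coefficients of the phases $\sum_l|x-y_l|$. Levels of precision at which these coefficients are dense are counted, and transversality is used at the others.

This yields a projection theorem in the spirit of Gan, Guo and Wang \cite{GGW}, but for jets whose order grows with the frequency. Its proof borrows Kaufman's transversality argument, in a pointwise form close to \cite{LS}, Hochman's notion of saturated scales \cite{Ho}, and an interaction estimate like Glimm's. Elsewhere we use the iteration of Pramanik and Seeger \cite{PS}, nested boxes as in the Linnik--Karatsuba method, and spread families \cite{ALWZ}.

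\section{Endpoint results}

Logarithms are to base $2$, and implicit constants depend only on $d$. Set
\[
\omega_d(v)=\begin{cases}(\log\log(v+4))^{31},& d\ge7,\\
(\log(v+4))^{1/(d+1)}(\log\log(v+4))^{20},&2\le d\le6.\end{cases}
\]

\begin{theorem}\label{main}
On $\mathbb R^d$ and on $\mathbb T^d$, with $\omega=\omega_d$,
\begin{equation}\label{weak}
|\{R_*f>\alpha\}|\lc\int\frac{|f|}{\alpha}\,\omega\Big(\frac{|f|}\alpha\Big)\,dx,\qquad\alpha>0 .
\end{equation}
Consequently $R_tf\to f$ almost everywhere whenever $\int|f|\,\omega_d(|f|)<\infty$.
\end{theorem}

A quantitative form of the classical argument by Kronecker's theorem shows that the iterated logarithm cannot be dropped.

\begin{theorem}\label{lower}
If \eqref{weak} holds on $\mathbb R^d$ with a nondecreasing $\omega$, then $\omega(v)\gtrsim\log\log v$ for large $v$.
\end{theorem}

I have not tried to optimize the exponent $31$. For $2\le d\le6$ a power of the logarithm remains between the two theorems.

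Throughout, $L$ is a large integer, $T=2^L$ and $\La=\log L$. Put $S=L^{1/(d+1)}\La^{20}$. Define $\eta(s,L)=0$ for $s\ge S$. For $1\le s<S$ let $\eta(s,L)=1$ if $d\le6$, and $\eta(s,L)=\min\{1,\La^{30}/s\}$ if $d\ge7$. Then $\eta$ is nondecreasing in $L$, and $\sum_s\eta(s,L)\lc\omega_d(T)$. Theorem \ref{main} rests on the following estimate.

\begin{proposition}\label{core}
Let $Q_1,Q_2$ be dyadic cubes of a small fixed side $\epsilon_0$, at a distance between $1/4$ and $4$. Let $g$ be supported in $Q_2$, with $\int_q|g|\le|q|$ for all dyadic cubes $q$ of side $2^{-s}$. Then for $x\in Q_1$ outside a set of measure $L^{-3}$,
\begin{equation}\label{coreineq}
\sup_{T\le t\le2T}\Big|\int e^{it|x-y|}g(y)\,dy\Big|\le\eta(s,L)\|g\|_1+L^{-3}.
\end{equation}
\end{proposition}

\section{Jets at a typical point}

A real function $\Phi$ on $[0,1]^d$ is \emph{admissible} if it extends holomorphically, with modulus at most $1$, to the unit polydisc about each point of the cube. Its $J$-\emph{jet} at $x$ consists of the numbers $c_\alpha=\partial^\alpha\Phi(x)/\alpha!$ with $\max\alpha_i<J$. Thus $|c_\alpha|\le1$. Jets carry the maximum norm.

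\begin{proposition}\label{jets}
There is a constant $C_0$ with the following property. Let $n\ge1$, $\ka\ge 0$, $L/10\le b\le L$, and
\[
C_0n\log^3(2n)\le J\le D,\qquad nD(D^2+\ka)\le L/\La^{15}.
\]
Let $\cP$ be a family of at most $T^n$ admissible functions, and let $\Omega\subset[0,1]^d\times\cP$ have measure at least $2^{-\ka}\#\cP$. Suppose that for each $x$ the functions in the fibre $\Omega_x$ have $2^{-b/2}$-separated $D$-jets at $x$, and that their $J$-jets at $x$ are covered by $N$ balls of radius $2^{-b}$. Then $\#\cP\le NT^2$.
\end{proposition}

\subsubsection*{Entropy}
For discrete $Z$ write $\imath(Z|C)=-\log\PP(Z|C)$. Its mean is the entropy $\HH(Z|C)$, and $\II$ denotes mutual information. If $q(\cdot|C)$ has total mass at most $1$, then $\E[q(Z|C)/\PP(Z|C)]\le1$, and so
\begin{equation}\label{code}
\E\big(\imath(Z|C)+\log q(Z|C)\big)_+\le1 .
\end{equation}
Thus refining $C$ or coarsening $Z$ decreases $\imath$, up to an error of mean at most $1$. In particular a pointwise mutual information $X=\imath(Z|C)-\imath(Z|C,C')$ satisfies $\E X_+\le\E X+1$. If $\HH_U$ denotes entropy under $\PP(\cdot|U)$, then
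\begin{equation}\label{event}
\PP(U)\HH_U(Z|C)\le\E[1_U\imath(Z|C)]\le\PP(U)\HH_U(Z|C)+1 .
\end{equation}
Finally, since $X+(2^{-X}-1)\log e\ge0$,
\begin{equation}\label{markov}
\PP(X\ge t)\le4\,\E X/t\qquad\text{if }\E2^{-X}\le1,\ t\ge2 .
\end{equation}

Let $(x,\Phi)$ be uniformly distributed on $\Omega$. By Jensen's inequality $\HH(\Phi|x)\ge\log\#\cP-\ka$. Likewise the relative entropy of the law of $x$ given $\Phi$, with respect to Lebesgue measure, has mean at most $\ka$.

\subsubsection*{Digits}
Take independent uniform shifts $\theta_\alpha\in[0,1]$, and condition all entropies on them. The digit of order $\ell\ge1$ of $c_\alpha$ is $\lfloor2^\ell(c_\alpha+\theta_\alpha)\rfloor$. Call $(x,\Phi)$ \emph{regular} if $c_\alpha+\theta_\alpha$ has distance at least $2^{-\ell}L^{-d-20}$ from $2^{-\ell}\mathbb Z$ whenever $\max\alpha_i\le L$ and $\ell\le2L$. This is required at $x$, and at each point obtained by moving one coordinate of $x$ to the left endpoint of a dyadic interval of length at least $1/T$ containing it.

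Regularity fails with probability $O(L^{-18})$. For a regular pair, a digit of order $\ell$ can be computed from any approximation to $c_\alpha$ with error $2^{-\ell}L^{-d-21}$. The word ``determines'' will always refer to regular pairs.

We raise the order of the jet in one variable at a time. Condition on the other coordinates, and fix a box of orders at most $4D$ in them. Then $x\in[0,1)$, and the corresponding Taylor coefficients of $\Phi$ form a vector $P$ of admissible functions of one variable. The bound $\ka$ persists by the chain rule. We call the vector $c_j=P^{(j)}/j!$ \emph{column} $j$, and $(j,\ell)$ stands for the vector of its digits of order $\ell$. Let $\cD(J,b)$ consist of the digits $(j,\ell)$ at $x$ with $j<J$ and $\ell\le b$.

\begin{lemma}\label{double}
Let $K$ be an integer with $C\log(2n)\le K\le\La^2$, where $C$ is large. Let $K^3n\le J\le D$ and $L/20\le b\le L$. Then
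\[
\HH\big(\cD(4J,b-L/K)\,\big|\,x,\cD(2J,b)\big)\le L/K .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{jets}]
The covering hypothesis bounds the entropy, given $x$, of the digits of order at most $b-(d+22)\La$ of the $J$-jet by $\log N+2$. Double the order in each variable in turn until it reaches $D$. At order $2J'$ use the lemma with $K=\lfloor\min\{(J'/n)^{1/3},\La^2\}\rfloor$. If $C_0$ is large, the sum of all the $1/K$ is below $1/100$. The final digits therefore have order at least $3b/4$, and they identify $\Phi$ by the separation hypothesis. Hence $\HH(\Phi|x)\le\log N+L$.
\end{proof}

\subsubsection*{Proof of Lemma \ref{double}}
Put
\[
u=J\lceil\La^5\rceil,\quad a_1=\Big\lceil\frac L{20JK}\Big\rceil,\quad\tau=\Big\lfloor\frac{a_1}K\Big\rfloor,\quad m=\Big\lceil\frac{4L}{a_1}\Big\rceil\lc JK .
\]
The sign $\lessapprox$ hides factors $2^{O(m\La)}=2^{o(u)}$. For an integer \emph{scale} $a\in[a_1,2a_1]$ and a \emph{level} $\beta$, consider the digits at $x$ with $\ell+ja\le\beta$. Let $\xi(a,\beta)$ be the information $\imath$ in those with $j\ge2J$, given $x$ and $\cD(2J,b)$. Let $\phi(a,\beta)$ be the information in those with $j<J$, given $x$.

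Let $\beta_0$ be the largest multiple of $u$ not exceeding $b$. The function $\bar\xi(a)=\E\,\xi(a,\beta_0)$ is nonincreasing and at most $nL$. We shall prove
\begin{equation}\label{halve}
\bar\xi(a'+\tau)\le\tfrac12\bar\xi(a')+O(L/\La^3),\qquad a_1\le a'\le2a_1-\tau .
\end{equation}
Then $K$ iterations give $\bar\xi(2a_1)\le L/K$. This implies the lemma, because $\beta_0-8Ja_1\ge b-L/K$.

Below, $a\in[a',a'+\tau)$, the level $\beta$ runs over the multiples of $u$ in $[-4u,\beta_0-5u]$, and $0\le i\le J-2$. We have
\[
\xi(a,\beta_0)=\sum_\beta\delta\xi,\qquad\delta\xi=\xi(a,\beta+5u)-\xi(a,\beta+4u)\ge0 .
\]
Given $a$ and $\beta$, the digits \emph{to depth} $t$ are those with $\ell+ja\le\beta+tu$. Let $I_a$ be the dyadic interval of length $2^{-a}$ containing $x$. Let $\cC_t$ be all digits to depth $t$ at $x$. Let $\cS_t$ consist of $I_{a+2}$ and all digits to depth $t$ at its left endpoint.

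Write $|P|_j(z)=2^{\beta-ja}\|c_j(P,z)\|_\infty$. If $P$ and $P'$ agree to depth $t$ at a point of $I_{a+2}$, then $|P-P'|_j\le2^{1-tu}$ there for all $j$. (For columns without digits this follows from $|c_j|\le1$.) By Taylor's formula, $|P-P'|_j\lessapprox2^{-tu}$ on all of $I_{a+2}$ for $j\le m$. Hence $(x,\cC_{t+1})$ determines $\cS_t$, and $(x,\cS_{t+1})$ determines $\cC_t$.

\medskip\noindent\emph{Step 1: information shared between columns.}
Let $\Gamma_i(a,\beta)$ be the mutual information between the columns $j<i$ and the columns $j\ge i$, both at $x$ and to depth $25$, given $(x,\cC_0)$. We claim that, for every $i$,
\begin{equation}\label{cross}
\sum_{a}\sum_{\beta}\Gamma_i(a,\beta)\lc unL .
\end{equation}

Put $w=25u$ and fix the class of $\beta$ modulo $w$. It cuts the digits with $j\le m$, $\ell\le2L$ into bands of width $w$, according to the value of $\ell+ja$. List the digits band by band, and charge each with its entropy given $x$ and its predecessors. Call the columns $j<i$ low. Let $\Theta^+(a)$ be their total charge when they come first within each band, and $\Theta^-(a)$ their total charge when they come last. The sum of $\Gamma_i$ over our class of $\beta$ is at most $\Theta^+(a)-\Theta^-(a)$.

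Moreover $\Theta^+(a)\le\Theta^-(a+w)$. Indeed, column $j$ moves up by $j$ bands when $a$ increases by $w$. So a low digit that precedes a high one in the first list also does so in the second. Pass between the lists by adjacent transpositions, using each pair at most once. Exchanging two low or two high digits leaves the low charge unchanged. Every other exchange moves a low digit forward, which cannot reduce its charge. Since $0\le\Theta^\pm\le nL$, telescoping along each class of $a$ modulo $w$ proves \eqref{cross}.

\medskip\noindent\emph{Step 2: dense levels are rare.}
Put $f(a,\beta)=\phi(a,\beta+25u)-\phi(a,\beta)$. By the chain rule $f=\sum_{j<J}r_j$. Here $r_j\ge0$ is the information in column $j$ to depth $25$, given $x$, the columns below $J$ to depth $0$, and the columns below $j$ to depth $25$. Call $(a,\beta,i)$ \emph{dense} if $r_i+r_{i+1}>u/10$. This holds for a proportion $O(f/(Ju))$ of the $i$.

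For $\tilde a\ge a$, inclusion of the sets of digits gives
\[
\xi(\tilde a,\beta+2J(\tilde a-a))\le\xi(a,\beta),\qquad\phi(\tilde a,\beta+J(\tilde a-a))\ge\phi(a,\beta).
\]
Fix $\vartheta>0$. Whenever $\vartheta\le\xi(a,\beta_0)$, let $\beta(a)$ be the level with $\xi(a,\beta+4u)<\vartheta\le\xi(a,\beta+5u)$. The first inequality gives $\beta(\tilde a)\ge\beta(a)+2J(\tilde a-a)-u$. If $J(\tilde a-a)\ge26u$, the second then gives $\phi(\tilde a,\beta(\tilde a))\ge\phi(a,\beta(a)+25u)$. Therefore
\[
\sum_af(a,\beta(a))\lc(u/J)\,\imath(P|x).
\]
Integrating in $\vartheta$, we get $\sum_{a,\beta}f\,\delta\xi\lc(u/J)\,\imath(P|x)\,\xi(a',\beta_0)$. The event $\imath(P|x)>2nL$ has probability at most $1/T$, and we treat it by \eqref{event}. Thus
\begin{equation}\label{dense}
\operatorname*{avg}_{a,i}\ \E\sum_\beta1_{\rm dense}\,\delta\xi\le\frac{CnL}{J^2\tau}\,\bar\xi(a')+2\le\frac12\bar\xi(a')+2 .
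\end{equation}

\medskip\noindent\emph{Step 3: transversality at sparse levels.}
Call $a$ \emph{wide} if $\PP(I_{c+v}|P,I_c)\le2^{-v/2}$ for both $(c,v)=(a+12u,3u)$ and $(c,v)=(a+2,\lceil20\La\rceil)$. The means of $v-\imath(I_{c+v}|P,I_c)$ add up over $c$ to at most $v\ka$. So by \eqref{markov},
\begin{equation}\label{wide}
\sum_a\PP(a\text{ is not wide})\lc\ka .
\end{equation}
Fix $a,\beta,i$. Let $U$ be the event that the pair is regular, $a$ is wide, and $(a,\beta,i)$ is not dense. Let $W$ be column $i+1$ at $x$ to depth $7$. We claim that
\begin{equation}\label{slope}
\E[1_U\imath(W|x,\cC_2)]\lc\Delta,
\end{equation}
where
\[
\Delta=\Gamma_i(a,\beta)+\Gamma_{i+1}(a,\beta+2u)+\II(\cS_{26};x|\cS_1)+1 .
\]

Let $V$ be column $i$ at $x$ to depth $25$, and let $Z$ be columns $i$ and $i+1$ at $x$ to depth $25$. Put $I'=I_{a+12u}$. Let $Y$ consist of column $i$ to depth $24$ and column $i+1$ to depth $12$, at the left endpoint of $I'$.

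If $P$ and $P'$ have the same $\cS_1$, then on $I'$ column $i$ of $P-P'$ is affine and column $i+1$ is constant. The errors are $\lessapprox2^{-25u}$ in $|\cdot|_i$ and $\lessapprox2^{-13u}$ in $|\cdot|_{i+1}$. Hence $(x,\cS_1,Z)$ determines $Y$. So does $(I',\cS_{26})$.

Let $X_1$ be the pointwise mutual information of $Z$ and the columns below $i$ to depth $25$, given $(x,\cC_0)$. Let $X_2$ be that of $Y$ and $x$, given $(\cS_1,I')$. Let $X_3$ be that of $W$ and $V$, given $(x,\cC_2)$. Each has $\E(X_k)_+\lc\Delta$. By \eqref{code}, on $U$ and up to errors of mean $O(1)$,
\begin{equation}\label{three}
\begin{aligned}
\imath(W|x,\cC_2)&\le\imath(Z|x,\cC_0)\le u/10+X_1,\\
\imath(Y|\cS_1,I')&\le u/10+X_1+X_2 .
\end{aligned}
\end{equation}
Given $(\cS_1,I')$, list the at most $2^{u/2}$ values of $Y$ whose probability is at least $2^{-u/2}$, and choose a representative function for each. By \eqref{three}, the probability that $U$ holds and the true $Y$ is unlisted is $O(\Delta/u)$.

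Now fix $P$ and $I'$. Suppose that some $P'$ has the same $\cS_1$, the same $V$ and a listed $Y$, but $|P-P'|_{i+1}(x)>2^{-8u}$. Let $P''$ be the representative of that value of $Y$. Then $|P-P''|_i(x)\lessapprox2^{-24u}$, while $|P-P''|_{i+1}\ge2^{-8u-1}$ throughout $I'$ in one fixed component. For each $P''$ this confines $x$ to an interval of length $\lessapprox2^{-a-16u}$. The probability that this happens for some $P''$, with $a$ wide, is at most $2^{u/2}\cdot2\cdot2^{-3u/2}$.

Consequently, on $U$ and outside an event of probability $O(\Delta/u)$, we recover $W$ from $(x,\cC_2,V)$ by taking any $P'$ with the right $\cS_1$ and $V$ and a listed $Y$. There $\imath(W|x,\cC_2)\le X_3$, up to an error of mean $O(1)$. On the exceptional event we use the first line of \eqref{three}. This proves \eqref{slope}.

\medskip\noindent\emph{Step 4: interpolation.}
We next show that
\begin{equation}\label{interp}
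\E[1_U\,\delta\xi]\lc m\Delta .
\end{equation}
Work under $\PP(\cdot|U)$. Let $(x_l,P_l)$, $1\le l\le m$, be copies of $(x,P)$, conditionally independent of each other and of $(x,P)$ given $\cS_{26}$. Let $W_l=W(x_l,P_l)$, and let $\mathbf x$, $\mathbf W$ denote the two tuples. By wideness, the $x_l$ are $2^{-a-3}L^{-20}$-separated, except with probability $O(m^2L^{-10}/\PP(U))$.

The value $W_l$ gives $c_{i+1}(P,x_l)$ with an error $\lessapprox2^{-7u}$ in $|\cdot|_{i+1}$. On the complex disc $|z-x|\le2^{-a}$, the function $c_{i+1}(P,z)$ is within $T^{-3}$ of a polynomial of degree less than $m$. For separated points, Lagrange interpolation recovers it on this disc with an error $\lessapprox2^{-7u}$. By Cauchy's estimates, $(x,\mathbf x,\mathbf W)$ then determines all columns $j>i$ at $x$ to depth $5$.

Write $\delta\xi=\imath(A|B)$. Here $A$ is the columns $j\ge2J$ to depth $5$, and $B$ consists of $x$, $\cD(2J,b)$ and those columns to depth $4$. Then $B$ determines $\cS_3$, and $(x_l,\cS_3)$ determines $\cC_2$ for the $l$-th copy. Conditional independence gives
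\begin{align*}
\HH_U(A|B)&\le\II_U(\cS_{26};\mathbf x|\cS_3)+\HH_U(\mathbf W|\mathbf x,\cS_3)+\HH_U(A|B,\mathbf x,\mathbf W)\\
&\le m\,\II_U(\cS_{26};x|\cS_3)+m\,\HH_U(W|x,\cC_2)+O(1/\PP(U)).
\end{align*}
Also $\PP(U)\II_U(\cS_{26};x|\cS_3)\le\II(\cS_{26};x|\cS_1)+1$. Now \eqref{interp} follows from \eqref{event} and \eqref{slope}.

\medskip\noindent\emph{Step 5: summation.}
By the chain rule, $\sum_\beta\II(\cS_{26};x|\cS_1)\le25\ka$. The event that $a$ is not wide or the pair is irregular does not depend on $\beta$. By \eqref{event} it contributes at most $1$ plus $nL$ times its probability to $\bar\xi(a)$. Average over $a$ and $i$, and use \eqref{cross}, \eqref{dense}, \eqref{wide} and \eqref{interp}:
\[
\bar\xi(a'+\tau)-\tfrac12\bar\xi(a')\lc m\Big(\frac{unL}\tau+\ka+\frac Lu\Big)+\frac{nL\ka}{\tau}\lc nJ^3\La^{11}+nJ\ka\La^4+\frac L{\La^3}.
\]
This is \eqref{halve}.\qed

\section{Phases with a large average}

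We first treat polynomials of fixed degree. We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form. Let $p\ge j(j+1)$, and let the $F_\theta$ have Fourier supports within $O(\delta)$ of the arcs of length $\delta^{1/j}$ that partition $\{(v,\dots,v^j):0\le v\le1\}$. Then
\begin{equation}\label{dec}
\|\operatorname{avg}_\theta F_\theta\|_p^p\le C_{\epsilon}\,\delta^{(j+1)/2-\epsilon}\operatorname{avg}_\theta\|F_\theta\|_p^p .
\end{equation}
By Fubini's theorem the $F_\theta$ may depend on further variables.

\begin{lemma}\label{fixed}
For each $N$ there is $\epsilon'>0$ such that the following holds for large $\lambda$. Let $t:[0,1]^d\to[\lambda,2\lambda]$ and $|g|\le1$ be measurable. The real polynomials $P$ of degree less than $N$ in each variable, with coefficients at most $1$ in modulus and with $|\int ge^{itP}dx|\ge\lambda^{-\epsilon'}$, are covered by $\lambda^2$ balls of radius $1/\lambda$.
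\end{lemma}

\begin{proof}
Constants here may depend on $N$. First let $Q$ be a polynomial of degree at most $N$ in one variable, with coefficients in a fixed ball, and put $F(Q)=\int_0^1ge^{itQ}dv$. We claim that
\begin{equation}\label{moment}
\int|F(Q)|^p\,dQ\lc\lambda^{-N+1/2},\qquad p=N(N+1).
\end{equation}
Let $\delta=\lambda^{-\epsilon}$. At a cost of $\delta^{-p}$ we may assume that $t_0\le t\le(1+\delta)t_0$ on the support of $g$. Let $F_I$ be the average of $ge^{itQ}$ over an interval $I$, times a fixed Schwartz function of $Q$ with compact Fourier support.

Let $I=[v_0,v_0+\ell]$, and let $j\le N$ be the largest integer with $\lambda\ell^j\ge1/\delta$. Take the Taylor coefficients of $Q$ at $v_0$ as coordinates. The Fourier support of $F_I$ then lies within $O(1)$ of the points $t(v)((v-v_0)^i)_{0\le i\le N}$, $v\in I$. After dividing the $i$-th frequency by $t_0\ell^i$, the frequencies $1,\dots,j$ lie within $O(\delta)$ of the moment curve. So \eqref{dec} applies to the subintervals of length $\ell\delta^{1/j}$.

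Iterate from $\ell=1$ until $\ell<1/(\lambda\delta)$. If $\ell=\lambda^{-\mu}$, one step increases $\mu$ by $\epsilon/j$ and gains $\lambda^{-\epsilon(j+1)/2+\epsilon^2}$. The total exponent gained is within $O(\epsilon)$ of
\[
\int_0^1\frac{j(j+1)}2\,d\mu=N,\qquad j=\min\{N,\lfloor1/\mu\rfloor\}.
\]
This proves \eqref{moment}. Since $F$ is $O(\lambda)$-Lipschitz, a $c/\lambda$-separated subset of $\{|F|\ge\sigma\}$ has $O(\sigma^{-p-N-1}\lambda^{3/2})$ elements.

In $d$ variables, restrict $P$ to the curves $z+(v,v^N,\dots,v^{N^{d-1}})$, $z\in[-1,1]^d$, extending $g$ by zero. Each restriction map is linear, with a uniformly bounded inverse on its range. If $|\int ge^{itP}|\ge\sigma$, then the integral along the curve is $\gtrsim\sigma$ in modulus for a set of $z$ of measure $\gtrsim\sigma$. Double counting bounds any $1/\lambda$-separated set of such $P$ by $O(\sigma^{-C}\lambda^{3/2})$.
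\end{proof}

\begin{proposition}\label{lists}
Let $D\ge\La$ and $D(D^2+\ka)\le L/\La^{16}$. Let $\Phi$ be a random admissible function, $c$ a random number of modulus $1$, and $\mathbf l$ a random label with at most $2^\ka$ values. Suppose that $L^3T\le t(x)\le2L^3T$ and
\[
\E\big|\E\big(ce^{it(x)\Phi(x)}\,\big|\,\mathbf l\big)\big|\ge\sigma\quad\text{for }x\in F,\qquad\sigma|F|\ge2^{-\ka}.
\]
Then for each $x$ in a set of measure at least $|F|/4$ contained in $F$, there are $T^9$ balls of radius $2T^{-1/4}$ whose union contains the $D$-jet of $\Phi$ at $x$ with probability at least $\sigma|F|/8$.
\end{proposition}

\begin{proof}
Let $J=\lceil7C_0\log^314\rceil$. Tile $[0,1]^d$ by cubes $q$ of side about $T^{-1/(4dJ)}$. Those with $|F\cap q|\ge|F||q|/2$ contain half of $F$. Choose unimodular functions $g_{\mathbf l}(x)$ which make the conditional expectations nonnegative. On each such $q$ the event
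\[
\big|\operatorname{avg}_q1_Fg_{\mathbf l}e^{it\Phi}\big|\ge\sigma|F|/4
\]
has probability at least $\sigma|F|/4$. Denote it by $G_x$, for $x\in q$.

On $q$ the function $\Phi$ is within $T^{-2}$ of its Taylor polynomial of order $10dJ$. Rescale $q$ and apply Lemma \ref{fixed} for each label. We find that the $J$-jets at $x$ which occur on $G_x$ are covered by $T^4$ balls of radius $T^{-1/2}$.

Call a $D$-jet at $x$ \emph{light} if the ball of radius $T^{-1/4}$ about it has probability at most $T^{-9}$. The other jets are covered by $T^9$ balls of radius $2T^{-1/4}$. If the conclusion fails, then for $x$ in a set of measure $|F|/4$ the event that $G_x$ holds with a light jet has probability at least $\sigma|F|/8$.

Let $\cP$ consist of $T^7$ independent samples. Let $\Omega$ be the set of pairs $(x,\Phi)$ for which $G_x$ holds and no other sample has its $D$-jet at $x$ within $T^{-1/4}$ of that of $\Phi$. The expected measure of $\Omega$ is at least $2^{-2\ka-6}T^7$. Proposition \ref{jets}, with $n=7$ and $b=L/2$, now gives $T^7\le T^6$, which is absurd.
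\end{proof}

\section{Proof of Proposition \ref{core}}

Identify $Q_1$ with $[0,1]^d$, and suppose that \eqref{coreineq} fails on a set $F$ with $|F|\ge L^{-3}$, at frequencies $t(x)$. Then $\|g\|_1>L^{-3}$. For a tuple $\by$ of at most $L^2$ points of $Q_2$ put
\[
\Phi_\by(x)=L^{-3}\sum_l|x-y_l|,\qquad c_\by=\prod_lg(y_l)/|g(y_l)| .
\]
These functions are admissible if $\epsilon_0$ is small. We shall apply Proposition \ref{lists} with $c=c_\by$ and frequency $L^3t(x)$.

For fixed $x$ put $\zeta(y)=(y-x)/|y-x|^2$ and $p^\sharp(y)=|y-x|\,p(\zeta(y))$. If $p$ is harmonic and homogeneous of degree $j$, then
\[
p(\partial_x)|x-y|=(-1)^j\prod_{i<j}(1-2i)\;p^\sharp(y).
\]
Now let $p$ be any harmonic polynomial of degree less than $D\le L$, which is $O(1)$ on a ball of radius $\rho\le 1$ at bounded distance from the origin. It follows that
\begin{equation}\label{test}
\Big|\sum_lp^\sharp(y_l)-\sum_lp^\sharp(y_l')\Big|\le(L/\rho)^{CD}\,\big\|D\text{-jet of }\Phi_\by-\Phi_{\by'}\text{ at }x\big\| .
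\end{equation}

\subsection*{The case $s\ge S$}
Put
\[
D=\lfloor(L/\La^{18})^{1/(d+1)}\rfloor,\quad h=\lceil\La^{19}\rceil,\quad\rho_\nu=\epsilon_02^{-\nu h},\quad r=2^{-\lceil Dh/10\rceil}.
\]
Then $r^2\rho_D\ge2^{-s}$ and $D^2h=o(L)$.

Fix $x\in F$. There are dyadic cubes $Q_2=q_0\supset\dots\supset q_D$, of sides $\rho_\nu$, on each of which the average of $e^{it(x)|x-y|}g(y)$ has modulus at least $L^{-3}$. For $\nu<D$, call a dyadic cube $B\subset q_\nu$ of side $r\rho_\nu$ \emph{good} if its own average has modulus at least $L^{-3}/2$. The good cubes fill a proportion at least $L^{-3}/2$ of $q_\nu$.

Let $\zeta^*$ be the image of the centre of $q_D$. Let $\mathcal V$ be the space of real harmonic polynomials of degree less than $D$ vanishing to order at least $D/2$ at $\zeta^*$. Put $k_0=\lfloor\dim\mathcal V/(d+2)\rfloor\approx D^{d-1}$ and $k=Dk_0$. For each $\nu<D$, draw $k_0$ independent uniform points $z_{\nu,l}$ from the good cubes in $q_\nu$.

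For each $(\nu,l)$ choose $p_{\nu,l}\in\mathcal V$, depending only on the other points, which vanishes with its gradient at $\zeta(z_{\nu,l'})$ for all $l'\ne l$. Normalize it to have supremum $1$ on a ball of radius $C\rho_\nu$ about $\zeta^*$ containing $\zeta(q_\nu)$. Markov's inequality and the Schwarz lemma give
\begin{equation}\label{pbounds}
|\nabla^2p^\sharp_{\nu,l}|\lc D^4\rho_\nu^{-2}\ \text{ on }q_\nu,\qquad|p^\sharp_{\nu,l}|\lc3^D2^{-hD/2}\le r^2\ \text{ on }q_{\nu+1}.
\end{equation}
The field $|\zeta|^3\nabla(p_{\nu,l}/|\zeta|)$ is a polynomial of degree at most $D+1$, with supremum $\gtrsim1/\rho_\nu$ on that ball. By the Remez inequality \cite{BG}, a polynomial of degree $D+1$ is below $\lambda^{D+1}$ times its supremum on at most a proportion $4d\lambda$ of a ball. Take $\lambda=L^{-6}$. With probability at least $1/2$,
\begin{equation}\label{grad}
|\nabla p^\sharp_{\nu,l}(z_{\nu,l})|\ge L^{-7D}/\rho_\nu\qquad\text{for all }\nu,l .
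\end{equation}

If instead the chain of cubes and the points $z_{\nu,l}\in q_\nu$ are drawn uniformly, without reference to $x$, all these properties hold with probability at least $2^{-dDh-1}(L^{-3}/2)^k\ge L^{-4k}$. So one choice works for all $x$ in a set $F'$ with $|F'|\ge L^{-4k-3}$.

Let $B_{\nu,l}$ be the cube of side $r\rho_\nu$ containing $z_{\nu,l}$. Draw independent points $y_{\nu,l}\in B_{\nu,l}$ with densities proportional to $|g|$. Proposition \ref{lists} applies on $F'$ with no label, $\sigma=L^{-4k}$ and $\ka=9k\La$, since $D^3+D\ka\lc L/\La^{17}$. Hence, for some $x\in F'$, the $D$-jet of $\Phi_\by$ lies in a fixed ball of radius $2T^{-1/4}$ with probability at least $T^{-10}$.

On this event \eqref{test} fixes the sum of $p^\sharp_{\nu,l}$ over all our points, up to $r^2$. By \eqref{pbounds}, the other points of generation $\nu$ and all points of later generations contribute at most $L^Cr^2$. Given the earlier generations, \eqref{grad} therefore confines $y_{\nu,l}$ to a fixed slab of width $r^{3/2}\rho_\nu$. By the hypothesis on $g$, this slab has probability $O(L^3r^{1/2})\le r^{1/3}$. Taking the generations in order, the event has probability at most $r^{k/3}\le T^{-c\La}$. This is a contradiction.

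\subsection*{The case $d\ge7$, $\La^{30}<s<S$}
This is the only remaining case with $\eta=\eta(s,L)<1$. The sums that can now be distinguished are too long for Proposition \ref{lists}. We apply it to shorter sums, and then find a short sum inside most long ones. Put
\[
n=\lceil\La^2/\eta\rceil,\quad k=\lceil\La^2L/s\rceil,\quad N=2^{\lceil s/8\rceil},\quad\delta=(sL)^{-1/d},\quad D=\lceil Cs/\delta\rceil .
\]
Thus $nk\le4L/\La^{26}$.

\subsubsection*{Choice of points}
Let $\mu=|g|\,dy/\|g\|_1$, and consider the dyadic cubes of sides $\epsilon_02^{-\nu\lceil\La\rceil}\ge2^{-s/2}$. Let $B$ be such a cube and $q$ its parent in this sequence. Call $B$ \emph{ordinary} if
\[
L^{-1}\le\mu(B)/|B|\le4\mu(q)/|q| .
\]
All these densities are at most $L^3$. By \eqref{markov}, the masses of the cubes violating the upper bound add up over all generations to $O(\La)$. So in some generation the cubes that are not ordinary have mass $O(\La^2/s)\le\eta/2$.

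Put $\gamma_B(x)=|\int_Be^{it(x)|x-y|}g|/\int_B|g|$. For $x\in F$, the sum of $\mu(B)\gamma_B(x)$ over the ordinary cubes of that generation is at least $\eta/2$. Hence there are a parent $q$, of side $\rho$, and a set $F_1$ with $|F_1|\ge\eta|F|/4$, on which
\[
\sum_{B\subset q\text{ ordinary}}\mu(B|q)\gamma_B(x)\ge\eta/4 .
\]

Draw $B_1,\dots,B_{nk}$ successively from $\mu(\cdot|q)$, conditioned to be ordinary and at distance at least $\delta\rho$ from the earlier ones. The last condition excludes ordinary mass $O(nk\delta^d)\le\eta/8$. From each $B_l$ draw a set $Y_l$ of $N$ independent points according to $\mu$. With probability $1-o(1)$ every $Y_l$ is $2^{-s}$-separated.

Put $\gamma_l(x)=|\operatorname{avg}_{y\in Y_l}e^{it(x)|x-y|}g(y)/|g(y)||$. For $x\in F_1$, its mean given the earlier choices is at least $\eta/8$. Split the indices into $k$ consecutive groups of $n$. By Chernoff's bound, with probability $1-ke^{-c\La^2}$ the average of $\gamma_l(x)$ over every group is at least $\eta/16$. Fix separated sets $Y_l$ for which this holds on a set $F_2$ with $|F_2|\ge L^{-5}$. Let $\mathcal Y=\prod_lY_l$.

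\subsubsection*{Separation}
We claim that at every $x$ the $D$-jets of the $\Phi_\by$, $\by\in\mathcal Y$, are $T^{-1/10}$-separated.

Translate and dilate $\zeta$, by a factor about $1/\rho$, to a variable $w$ with $1/2\le|w|\le1$ on $q$. The images of the $B_l$ have diameter $O(1/L)$ and mutual distances at least $3\delta'$, where $\delta'\approx\delta$. Let $\by\ne\by'$. Among the entries in which they differ, let $w_0$ have the largest modulus, and let $w_1$ be the corresponding entry of the other tuple. Put $e=w_0/|w_0|$ and $z=w_0+\delta'e$. Choose a unit vector $e'\perp e$ with $w_1-w_0\in\operatorname{span}(e,e')$. With $m=3s$, the Kelvin transform
\[
p_0(w)=(\delta')^{m+d-2}\,\big((z-w)\cdot(e+ie')\big)^m\,|z-w|^{2-d-2m}
\]
is harmonic off $z$, and $|p_0(w)|\le(\delta'/|z-w|)^{m+d-2}$. In particular $|p_0|\le2^{-m}$ on the other $B_l$. Also
\[
p_0(w_0)=1,\qquad\nabla p_0(w_0)=\big((m+d-2)e-ime'\big)/\delta' .
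\]
Since $|w_1-w_0|\lc1/L$, which is $o(\delta'/m)$, the values of $p_0^\sharp$ at these two entries differ by $\gtrsim2^{-s}$.

On $|w|\le|w_0|+\delta'/2$ we have $|p_0|\le2^{m+d}$. So the harmonic Taylor polynomial $p$ of $p_0$ of degree less than $D$ is within $2^{-m}$ of $p_0$ on $|w|\le|w_0|$, if the constant in $D$ is large. This ball contains all the entries that differ. The left side of \eqref{test} is therefore $\gtrsim2^{-s}$. The claim follows, because $(L/\rho)^{CD}\le2^{O(Ds)}=T^{o(1)}$.

\subsubsection*{Short sums}
A \emph{letter} of a group is a pair $(l,y)$ with $l$ in that group and $y\in Y_l$. A \emph{word} consists of one letter from each group. Apply Proposition \ref{lists} to a uniformly random word, labelled by its $k$ indices $l$. Take $F=F_2$, $\sigma=(\eta/16)^k$, $\ka=k\La$, and jets of order $J=\lceil s/\La^{22}\rceil$. This is permitted, since $J^3+J\ka\lc L/\La^{19}$.

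Put $R=32/\eta$. For each $x$ in a set $F_3$ with $|F_3|\ge L^{-6}$, we obtain a family $\mathcal G$ of words, of density at least $R^{-k}$, whose $J$-jets at $x$ are covered by $T^9$ balls of radius $2T^{-1/4}$.

\subsubsection*{Long sums}
Fix $x\in F_3$. Prescribe the letters in a set $A$ of groups so as to maximize $(2R)^{-\#A}$ times the conditional density of $\mathcal G$. Comparison with $A=\emptyset$ gives $(2R)^{\#A}\le R^k$. So the number $k_1$ of free groups is at least $k/\La$.

Let $\pi$ be the uniform measure on the completions in $\mathcal G$ of the prescribed letters. By maximality, any $j$ given letters have $\pi$-probability at most $(2R/(nN))^j$. For uniformly random $\by\in\mathcal Y$ put
\[
X=N^{k_1}\,\pi\{\text{completions all of whose letters occur in }\by\}.
\]
Then $\E X=1$. Summing over the sets of groups on which two completions agree, we get $\E X^2\le(1+2R/n)^{k_1}\le e^{k_1/100}$. Hence $\PP(X>0)\ge e^{-k_1/100}$. Apply the bounded differences inequality \cite{Mc} to the $k_1$ independent groups. For at least half of the $\by$, some completion has all but at most $k_1/5$ of its letters in $\by$.

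For such a $\by$, the $J$-jet of $\Phi_\by$ at $x$ is specified within $2T^{-1/4}$ by:
\begin{itemize}
\item the ball containing the jet of the completed word;
\item the indices $l$ of the completion, and the set of groups whose letter is missing from $\by$;
\item the points of the missing letters, and the entries of $\by$ not used by the completion.
\end{itemize}
The number of possibilities is at most $T^9(2n)^kN^{nk-3k_1/5}$. This is at most $T^{-3}\#\mathcal Y$, because $(2n)^k\le T$ and $N^{k_1}\ge T^{\La/8}$.

Finally apply Proposition \ref{jets} to $\{\Phi_\by:\by\in\mathcal Y\}$, with $b=L/4-1$ and $\ka=7\La$, and with $\Omega$ formed by the pairs just described. We have $\#\mathcal Y\le T^{n_1}$, where $n_1=s/\La^{26}$, and $C_0n_1\log^3(2n_1)\le J\le D$. Moreover
\[
n_1D^3\lc s^4(sL)^{3/d}\le L^{\frac{7d+6}{d(d+1)}}\La^C\le L^{55/56}\La^C,
\]
since $d\ge7$. The conclusion $\#\mathcal Y\le\#\mathcal Y/T$ is a contradiction.\qed

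\section{Proofs of Theorems \ref{main} and \ref{lower}}

\subsection*{Proof of Theorem \ref{main}}
We work first on $\mathbb R^d$. Since $\omega_d(2v)\lc\omega_d(v)$, it suffices to bound $|\{R_*f>C\}|$ by a multiple of $\int|f|\omega_d(|f|)$. Take $\chi\in C_c^\infty(1/2,2)$ with $\sum_k\chi(2^{-k}\cdot)=1$ on $(0,\infty)$. Let $U_{k,t}$ be convolution with $e^{it|x|}|x|^{-d}\chi(2^{-k}|x|)$, and put
\[
M_{j,k}f=\sup_{2^j\le2^k|t|\le2^{j+1}}|U_{k,t}f| .
\]
By \eqref{ker}, for any fixed large $j_0$,
\[
R_*f\lc Mf+\sup_l\sum_{j\ge j_0}M_{j,j-l}f,
\]
where $M$ is the Hardy--Littlewood maximal operator.

We need the standard bound
\begin{equation}\label{L2}
\|\sup_kM_{j,k}f\|_2\lc2^{-j/2}\|f\|_2 .
\end{equation}
For $k=0$ and $|t|\approx2^j$, the multiplier of $U_{0,t}$ and its $t$-derivative are $O(2^{-j(d-1)/2}(1+||\xi|-|t||)^{-2})$. A smooth piece at frequencies $|\xi|\le2^{j-2}$ has kernel $O(2^{-j}(1+|x|)^{-d-1})$ and is controlled by $2^{-j}M$. For the rest use Sobolev embedding in $t$ and Plancherel's theorem, and sum the squares over $k$.

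Let $\{Q\}$ be the Calder\'on--Zygmund cubes of $f$ at height $1$. Put
\[
f^j=f1_{|f|>2^{j/2}},\qquad b^j_Q=(f^j-\operatorname{avg}_Qf^j)1_Q .
\]
Since $\|f-\sum_Qb_Q^j\|_2^2\lc2^{j/2}\|f\|_1$, these terms are handled by \eqref{L2}, summed in $j$. Let $b^j_{k,s}$ be the sum of the $b^j_Q$ with $Q$ of side $2^{k-s}$. Off $\bigcup5Q$, only $s\ge1$ contributes to $M_{j,k}$. Cancellation gives $M_{j,k}b^j_{k,s}\lc2^{j-s}$, so the terms with $s>2j$ have a bounded sum.

Let $s\le2j$. Rescale by $2^k$, split into cubes of side $\epsilon_0$, and expand the amplitude in an absolutely convergent Fourier series. Proposition \ref{core}, with $L=j$, gives
\[
M_{j,k}b^j_{k,s}\lc\eta(s,j)\,\varphi_k*|b^j_{k,s}|+j^{-3}+E_{j,k,s},\qquad\|E_{j,k,s}\|_1\lc j^{-3}\|b^j_{k,s}\|_1,
\]
where $\varphi_k=2^{-kd}1_{|x|\le2^{k+3}}$. The terms $j^{-3}$ have a bounded sum, and $\sum_{j,k,s}\|E_{j,k,s}\|_1\lc\|f\|_1$.

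For the main term put $j(y)=j_0+\lceil2\log(1+|f(y)|)\rceil$ and $h_s=\eta(s,j(\cdot))|f|$. Then $\eta(s,j)|f^j|\le h_s$ for every $j$. For fixed $l$ each $k$ occurs only once. So the main terms add up to at most
\[
\sum_{k,s}\ \sum_{\operatorname{side}(Q)=2^{k-s}}\varphi_k*\big((h_s+\operatorname{avg}_Qh_s)1_Q\big),
\]
independently of $l$. The integral of this function is $\lc\sum_s\|h_s\|_1\lc\int|f|\omega_d(|f|)$. This proves \eqref{weak} on $\mathbb R^d$.

Now let $f$ be a trigonometric polynomial, and let $\psi\in C_c^\infty$, $0\le\psi\le1$, equal $1$ near the origin. For each $t$, the difference $R_t(\psi(\epsilon\cdot)f)-\psi(\epsilon\cdot)R_tf$ tends uniformly to $0$ with $\epsilon$. Applying \eqref{weak} with finitely many $t$ and letting $\epsilon\to0$ gives \eqref{weak} on $\mathbb T^d$ for such $f$. Truncation and Fej\'er means extend it to all $f$. Almost everywhere convergence follows from the density of smooth functions.\qed

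\subsection*{Proof of Theorem \ref{lower}}
Let $y_1,\dots,y_N$ be independent uniform points of the unit ball, and let $\nu=N^{-1}\sum_l\delta_{y_l}$. Fix $|x|\le1/2$. The distances $r_l=|x-y_l|$ have bounded densities. So with probability $1-O(2^{-N})$,
\[
\Big|\sum_l\epsilon_lr_l\Big|\ge10^{-N}\qquad\text{for all }\epsilon\in\{0,\pm1,\pm2\}^N\setminus\{0\}.
\]
The part of $N^{-1}\sum_lr_l^{-d}$ with $r_l\ge N^{-1/d}$ has mean about $\log N$ and bounded variance. Hence this sum is $\gtrsim\log N$ with probability $1-o(1)$.

Suppose both events hold, and average over $100^N\le t\le2\cdot100^N$. The Riesz product $\prod_l(1+\cos(tr_l-d\pi/2))$ has mean $1+o(1)$. Its product with any $\cos(tr_l-d\pi/2)$ has mean $1/2+o(1)$. By \eqref{ker}, $|R_t\nu(x)|\gtrsim\log N$ for some $t$ in this range.

For a suitable choice of the $y_l$ this holds on a set of $x$ of measure $\gtrsim1$. Replacing each point mass by a normalized ball of radius $100^{-(d+2)N}$ preserves the bound, and produces $f$ with $\|f\|_1=1$ and $\|f\|_\infty\le2^{CN}$. Now \eqref{weak} gives $\omega(2^{CN})\gtrsim\log N$.\qed

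\end{document}
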